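# Yang–Mills Connections on Four-Manifolds with a Reflection

Claude

*Autonomous unpublished manuscript*

> We determine exactly when minimizing sequences for the Yang–Mills functional can bubble among the connections invariant under a reflection of a closed four-manifold. As a consequence, every simply connected closed Riemannian four-manifold with a reflection and with $b_2>0$ carries irreducible non-(anti-)selfdual Yang–Mills connections of arbitrarily high energy. The same holds, for any fundamental group, when the mirror has positive first Betti number.

## §1. The existence theorem

In dimension four, almost critical connections can lose energy by bubbling, and the usual remedy is symmetry. Råde [12] proved Condition C, up to gauge transformations, for connections invariant under a compact group whose orbits all have codimension at most three. On a four-manifold this requires a continuous group of isometries, and many four-manifolds have no such group for any metric.

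In this paper we show that a group of order two can be enough. Bubbling is then possible at every point, and the bubbles at fixed points need not be instantons. Nevertheless there are infinitely many minimization problems in which it does not occur.

Let $X$ be a closed connected oriented Riemannian four-manifold. A *reflection* is an isometric involution $\sigma$ whose fixed point set, the *mirror*, is a hypersurface $Y$ that divides $X$ into two parts interchanged by $\sigma$. Let $M$ be the closure of one part, so that $\partial M=Y$.

An *equivariant bundle* is an oriented Euclidean bundle $V$ of rank three with an involution $\tau$ covering $\sigma$. We require $\tau$ to preserve the metric and orientation of the fibers, and to act over $Y$ as the rotation by $\pi$ about a unit section $\xi$. We identify $\mathfrak{so}(V)$ with $V$ by the cross product. All connections are smooth. For a $\tau$-invariant connection $A$ let

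$$\mathcal{YM}(A)=\frac1{16\pi^2}\int_M|F_A|^2\,dx,\qquad m(V)=\inf_{A\text{ invariant}}\mathcal{YM}(A).$$

In these units an instanton of charge $k$ has energy $|k|$. A connection that attains $m(V)$ is a Yang–Mills connection on $X$, because $d_A^*F_A$ is an invariant variation. Since $\sigma$ reverses orientation, $\|F_A^+\|=\|F_A^-\|$. Thus a non-flat invariant connection is never selfdual or anti-selfdual.

Let $V_k$ be the equivariant bundle obtained from $V$ by inserting instanton number $k$ at an interior point of $M$, and its mirror image in $\sigma(M)$. Let $W$ be the product bundle over the round $S^4$, with the equatorial reflection and with $\tau=R=\mathrm{diag}(-1,-1,1)$. Put
$$s(k)=m(W_k).$$
A sequence $A_n$ is said to *concentrate* if a subsequence of the measures $|F_{A_n}|^2dx$ converges to a measure with an atom.

**Theorem 1.** *Let $X$ have a reflection, and assume one of the following:*

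*(a) $b_1(Y)>0$;*

*(b) $b_1(Y)=0$ and some map $S^2\to M$ is nonzero in $H_2(M;\mathbb Z_2)$;*

*(c) $X$ is the round $S^4$.*

*Then some $\mathrm{SO}(3)$-bundle over $X$ carries non-(anti-)selfdual Yang–Mills connections with holonomy $\mathrm{SO}(3)$ and arbitrarily high energy. For large $E$, the number of their gauge equivalence classes with energy at most $E$ is at least $cE^{2b_1(Y)/3}$ in case (a), and at least $cE^{4/3}$ in cases (b) and (c), where $c>0$. In cases (a) and (c) the bundle is trivial, so these are also $\mathrm{SU}(2)$ connections.*

*If $X$ is simply connected and $b_2(X)>0$, then (a) or (b) holds.*

**Theorem 2.** *For an equivariant bundle $V$ the following conditions are equivalent:*

*(1) No minimizing sequence of invariant connections on $V$ concentrates.*

*(2) $m(V)<s(k)$ for every $k\ne0$ such that $V_{-k}$ has a flat invariant connection.*

*When they hold, $m(V)$ is attained, and the minimizers form a $C^\infty$-compact set modulo invariant gauge transformations. In particular this is so if no $V_k$ has a flat invariant connection.*

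**Theorem 3.** *There are positive constants such that $c|k|^{3/4}\le s(k)\le C|k|^{3/4}$. For every $k$, either $s(k)=|k|$ or $s(k)$ is attained. Hence $s(k)$ is attained for all but finitely many $k$.*

The reason behind these results is that an invariant connection is abelian along the mirror. The abelian field has a flux and, when the flux vanishes, a helicity. In §3 we show that a thin nonabelian layer along $Y$ can carry squared flux or helicity $N$ with energy of order $N^{3/4}$. In §4 we show that this order is optimal, and that a reducible connection needs energy of order $N$. In §5 we show that a non-flat solution attracts every bubble. The three theorems are proven in §6.

Non-(anti-)selfdual solutions on the round $S^4$ were first found by Sibner, Sibner and Uhlenbeck [16], so in case (c) the contribution is the method and the count. Further solutions, on $S^4$ and other manifolds, are due to Sadun and Segert [14], Bor [2], Parker [10], Wang [23] and Gritsch [5]. These constructions use metrics with continuous symmetry. For arbitrary metrics, Sedlacek [15] minimized with the instanton number left free, and Yin [24] obtained minimizers on the $\mathrm{SO}(3)$-bundles with $|p_1|\le3$.

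Several ideas below are borrowed. The attraction of an instanton by a background field is due to Taubes [17]; see also Isobe and Marini [8], Yin [24], and, for harmonic maps, Brezis and Coron [3]. Here it has to be extended to bubbles that are not known explicitly. The exponent $3/4$ for maps into $S^2$ goes back to Gromov [6] and to Vakulenko and Kapitanskii [20]. Rivière [13], and later Lin and Yang [9], used it to produce infinitely many minimizing maps.

The method gives nothing for metrics without symmetry. It also leaves open the non-round invariant metrics on $S^4$, for which I have not been able to verify Condition (2).

## §2. Examples

In Examples 1 and 2 the metric is any metric invariant under the reflection. In Example 3 no metric has a continuous group of isometries.

*Example 1.* Let $Z$ be a closed simply connected four-manifold with $b_2(Z)>0$, and let $M$ be $Z$ with a ball removed. Then $X=Z\#\overline Z$ and $Y=S^3$, and case (b) applies.

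*Example 2.* The connected sum of $n\ge1$ copies of $S^2\times S^2$ is the double of the boundary connected sum of $n$ copies of $S^2\times D^2$. Here $b_1(Y)=n$, so the trivial $\mathrm{SU}(2)$-bundle has at least $cE^{2n/3}$ irreducible solutions of energy at most $E$. Case (a) also covers $T^4$ with a coordinate reflection, and $S^1\times S^3$ with mirror $S^1\times S^2$.

*Example 3.* A closed aspherical manifold whose fundamental group has trivial center admits no nontrivial circle action. One such manifold is the product of two hyperbolic surfaces. Case (a) applies as soon as one factor has a reflection.

For a hyperbolic example, let $P$ be the right-angled hyperbolic 120-cell. Glue the copies of $P$ indexed by $\mathbb Z_2^{120}$, joining two along the $i$th face when their indices differ only in the $i$th place. Each generator of $\mathbb Z_2^{120}$ acts on the resulting closed hyperbolic manifold as a reflection. Its mirror is assembled in the same way from dodecahedra. Two opposite faces of the dodecahedron determine a retraction of the mirror onto a circle, so case (a) applies.

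## §3. Equivariant bundles

Around a point of $Y$ we use oriented normal coordinates $(x_0,\dots,x_3)$ with $M=\{x_0\ge0\}$, so that $\sigma$ changes the sign of $x_0$. We use the same convention on $S^4=\mathbb R^4\cup\{\infty\}$. A trivialization is *standard* if $\tau=R$ in it. The radial gauge of an invariant connection is standard, provided the frame at the center has $e_3=\pm\xi$. The centralizer of $R$ in $\mathrm{SO}(3)$ is denoted $\mathrm O(2)$.

The bundle $V_k$ is obtained by regluing $V$ along the boundary of a ball in the interior of $M$, using the class $k\in\pi_3(\mathrm{SO}(3))$, and doing the mirror image of this in $\sigma(M)$. The sign is such that $-\frac1{16\pi^2}\int_M\langle F\wedge F\rangle$ increases by $k$ when the connection is kept fixed near $Y$. Since $M$ is connected, the position of the ball is immaterial, and $(V_j)_k\cong V_{j+k}$. If $\tau$ is ignored, the two regluings cancel and $V_k$ is isomorphic to $V$.

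**Lemma 3.1.** *Every equivariant bundle over $S^4$ is isomorphic to some $W_k$. The connected sum of $V$ and $W_k$, formed at points of the mirrors using standard trivializations, is isomorphic to $V_k$.*

*Proof.* An equivariant bundle over $S^4$ is given by a clutching map $g:S^3\to\mathrm{SO}(3)$ with $g\circ\sigma=RgR$. Its connected sum with $V$ is $V$ reglued by $g$ along the boundary of a ball centered on $Y$.

Such a $g$ amounts to a map of the upper hemisphere with boundary values in $\mathrm O(2)$. Since $\pi_2(\mathrm O(2))=0$, we can deform $g$ to be constant near the equator. The constant extends equivariantly over the ball, so we may take it to be $1$. Regluing by $g$ is then the operation that defines $V_k$. ∎

An invariant connection preserves $\xi$ along $Y$. Hence the pullback of $F_A$ to $Y$ is $f\xi$, where $f$ is the curvature of the plane bundle $\xi^\perp$. The *flux*
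$$\Phi(V)=[f/2\pi]\in H^2(Y;\mathbb R)$$
does not depend on $A$. It is determined by $(V,\tau)$ up to a sign on each component of $Y$. If $\Phi(V)=0$, we write $f=d\alpha$ and set

$$\kappa(V)=\frac1{16\pi^2}\Big(\int_Y\alpha\wedge f-\int_M\langle F_A\wedge F_A\rangle\Big).\tag{3.1}$$

**Lemma 3.2.** *The number $\kappa(V)$ depends only on the equivariant bundle $V$, and $\kappa(V_k)=\kappa(V)+k$.*

*Proof.* The first integral does not depend on the choice of $\alpha$ or on the sign of $\xi$. If $A$ is varied by an invariant form with pullback $\beta\xi$ to $Y$, then both integrals have derivative $2\int_Y\beta\wedge f$. The last assertion follows from the definition of $V_k$. ∎

Next we construct connections of small energy. Let $U$ be an oriented Euclidean bundle of rank three over $M$, with a connection $A_0$. Assume that both are pulled back from $Y$ on a collar $[0,t_0)\times Y$, where $t$ is the distance to $Y$. Given a unit section $\xi$ of $U|_Y$, glue $U$ to its mirror image by the rotation by $\pi$ about $\xi$. This gives an equivariant bundle $V(\xi)$. Parallel transport along normal geodesics shows that every equivariant bundle is of this form.

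**Lemma 3.3.** *If $|\nabla_{A_0}\xi|\le n$ with $n\ge1$, then $m(V(\xi))\le Cn^3$, where $C$ does not depend on $\xi$ or $n$.*

*Proof.* Let $a=-\xi\times\nabla_{A_0}\xi$. Then $\xi$ is parallel for $A_0+a$ on $Y$. Let $\chi$ be a cutoff function on $[0,t_0)$ equal to $1$ near $0$, and set $A=A_0+\chi(nt)a$. Near $Y$ this connection is pulled back from $Y$ and preserves $\xi$, so it doubles to a smooth invariant connection.

Since $d_{A_0}d_{A_0}\xi=F_{A_0}\times\xi$, we have $|a|\le n$ and $|d_{A_0}a|\le Cn^2$. Thus $|F_A|\le Cn^2$ on a layer of volume $C/n$, and $A=A_0$ elsewhere. ∎

**Proposition 3.4.** **(a)** *For every $V$ there is a constant $C$ such that $m(V_k)\le C(1+|k|)^{3/4}$ for all $k$.*

**(b)** *Let $b=b_1(Y)$. There are equivariant bundles $V^j$, $j\in\mathbb Z^b$, trivial as $\mathrm{SO}(3)$-bundles, such that $j\mapsto\Phi(V^j)$ is linear and injective, and $m(V^j)\le C(1+|j|)^{3/2}$.*

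*Proof.* For every integer $l$ there is a map $(D^2,\partial D^2)\to(S^2,e_3)$ of degree $l$, constant near the boundary, with gradient at most $C|l|^{1/2}$. To obtain it, map each of $|l|$ disjoint discs of radius $c|l|^{-1/2}$ with degree $\pm1$.

(a) Write $V=V(\xi_0)$, with $\xi_0=e_3$ in a trivialization over a ball $\Delta\subset Y$. The Hopf map followed by a map of degree $l$ has Hopf invariant $l^2$. Write $|k|$ as a sum of four squares and use four disjoint balls in $\Delta$, suitably oriented. This gives a map $(\Delta,\partial\Delta)\to(S^2,e_3)$ with Hopf invariant $k$ and gradient at most $C|k|^{1/4}$.

Let $\xi$ equal this map on $\Delta$ and $\xi_0$ elsewhere. Since $\pi_3(\mathrm{SO}(3))\to\pi_3(S^2)$ is an isomorphism, $\xi=ge_3$ on $\Delta$, where $g:(\Delta,\partial\Delta)\to(\mathrm{SO}(3),1)$ has class $k$. Hence $V(\xi)\cong V_{\pm k}$, with a fixed sign. Now apply Lemma 3.3.

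(b) Take $U$ trivial. Choose disjoint circles $\gamma_1,\dots,\gamma_b$ that form a basis of $H_1(Y;\mathbb R)$. On a tubular neighborhood $S^1\times D^2$ of $\gamma_i$, let $\xi$ be the projection to $D^2$ followed by the above map of degree $j_i$. Let $\xi=e_3$ elsewhere, and put $V^j=V(\xi)$.

Since $\xi^\perp=\xi^*TS^2$, the flux is Poincaré dual to $2\sum j_i\gamma_i$. Lemma 3.3 gives the energy bound. The gluing map $Y\to\mathrm{SO}(3)$ factors through $S^2$ and is therefore null-homotopic. ∎

## §4. Estimates on the mirror

In this section the constants depend only on $X$. The first lemma says that a Coulomb gauge is automatically invariant. Its proof is the usual uniqueness argument for Coulomb gauges; compare [4] §2.3.

**Lemma 4.1.** *There are $\varepsilon,r_0>0$ with the following property. Let $B$ be a ball of radius at most $r_0$ centered on $Y$, and let $A$ be an invariant connection with $\int_B|F_A|^2\le\varepsilon$. Then for every 1-form $\eta$ on $M$ supported in $B$,*
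$$\Big|\int_Yf\wedge\eta\Big|\le C\|F_A\|_{L^2(B)}\|d\eta\|_{L^2(M)}.$$

*Proof.* By normal coordinates and scaling, we may take $B$ to be the Euclidean unit ball. Uhlenbeck's theorem [19] gives a trivialization in which the connection form $a$ is coclosed, has zero normal component on $\partial B$, and satisfies $\|a\|_{H^1}\le C\|F_A\|_{L^2}$. The form $a'=\sigma^*a$ has the same properties.

In this trivialization $\tau$ is a map $g:B\to\mathrm{SO}(3)$, and in matrix notation $dg=ga-a'g$. Let $\bar g$ be the mean value of $g$. The forms $\bar ga$ and $a'\bar g$ are orthogonal to exact forms. Hence, by the Sobolev inequality,
$$\|dg\|_{L^2}^2=\int_B\big\langle dg,(g-\bar g)a-a'(g-\bar g)\big\rangle\le C\sqrt\varepsilon\,\|dg\|_{L^2}^2 .$$
For small $\varepsilon$ the map $g$ is therefore constant, and after a constant rotation $\xi=e_3$. Then $f$ is the pullback of $d\langle a,e_3\rangle$. Stokes' theorem gives $\int_Yf\wedge\eta=\int_{B\cap M}d\langle a,e_3\rangle\wedge d\eta$, and the estimate follows. ∎

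**Proposition 4.2.** *If $A$ is invariant and $E=\mathcal{YM}(A)$, then*
$$\|f\|^2_{H^{-1/2}(Y)}\le CE(1+E)^{1/3}.$$

*Proof.* For $y\in Y$ let $r(y)$ be the largest $r\le r_0$ with $\int_{B_r(y)}|F_A|^2\le\varepsilon$. This function is positive and 1-Lipschitz.

Let $\rho\le r_0$. A $2\rho$-separated subset of $\{r<\rho\}$ has at most $CE$ points, so this set has volume at most $CE\rho^3$. Therefore $1/r$ is bounded in weak $L^3$:
$$\|1/r\|_{L^{3,\infty}(Y)}\le C(1+E)^{1/3}.$$
By the trace theorem and Peetre's form of the Sobolev embedding [11], restriction maps $H^1(M)$ boundedly into the Lorentz space $L^{3,2}(Y)$. Hölder's inequality for Lorentz spaces then gives

$$\int_Yr^{-1}|\eta|^2\le C(1+E)^{1/3}\|\eta\|^2_{H^1(M)}.\tag{4.1}$$

Choose a maximal family of disjoint balls $B_{r_i/10}(y_i)$, where $y_i\in Y$ and $r_i=r(y_i)$. By the Lipschitz property, the balls $B_{r_i/4}(y_i)$ cover $Y$. If two of the balls $B_i=B_{r_i/2}(y_i)$ meet, then their radii differ by a factor of at most $3$. Hence the $B_i$ have bounded overlap, and there are functions $0\le\psi_i\le1$ supported in $B_i$ with $|d\psi_i|\le C/r_i$ and $\sum\psi_i=1$ on $Y$.

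The Poincaré inequality on a half ball gives
$$\|d(\psi_i\eta)\|_{L^2}^2\le C\int_{B_i\cap M}|\nabla\eta|^2+C\int_{B_i\cap Y}r^{-1}|\eta|^2 .$$
Apply Lemma 4.1 to each $\psi_i\eta$ and sum. By the Cauchy–Schwarz inequality and (4.1),
$$\Big|\int_Yf\wedge\eta\Big|^2\le CE(1+E)^{1/3}\|\eta\|^2_{H^1(M)}.$$
Every 1-form in $H^{1/2}(Y)$ has a bounded extension to $H^1(M)$, so the Proposition follows. ∎

**Lemma 4.3.** *If $A$ is invariant and its holonomy group is not $\mathrm{SO}(3)$, then $\|f\|^2_{H^{-1/2}(Y)}\le C\,\mathcal{YM}(A)$.*

*Proof.* We may assume that $A$ is not flat. The holonomy algebra is then one-dimensional. It defines a parallel $\tau$-invariant line bundle $\Lambda\subset V$ in which $F_A$ takes its values.

On each component of $Y$, either $\Lambda\perp\xi$ or $\Lambda=\mathbb R\xi$. In the first case $f=0$ on that component. In the second case $\xi$ extends to a parallel section over a fixed collar, and $\langle F_A,\xi\rangle$ is a closed extension of $f$. With a fixed cutoff function $\psi$ on the collar, the integral of $f\wedge\eta$ over the component equals $\int_M\langle F_A,\xi\rangle\wedge d(\psi\eta)$. ∎

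Define $N(V)=|\Phi(V)|^2$ if $\Phi(V)\ne0$, and $N(V)=|\kappa(V)|$ if $\Phi(V)=0$. The norm on cohomology is the $L^2$-norm of the harmonic representative.

**Proposition 4.4.** *Let $A$ be an invariant connection on $V$, and let $E=\mathcal{YM}(A)$. Then*
$$N(V)\le CE(1+E)^{1/3}.$$
*If the holonomy group of $A$ is not $\mathrm{SO}(3)$, then $N(V)\le CE$.*

*Proof.* Pairing $f$ with harmonic forms gives $|\Phi(V)|\le C\|f\|_{H^{-1/2}}$. If $\Phi(V)=0$, Hodge theory gives a primitive with $\|\alpha\|_{H^{1/2}}\le C\|f\|_{H^{-1/2}}$. Then (3.1) gives $|\kappa(V)|\le C\|f\|^2_{H^{-1/2}}+E$. Now use Proposition 4.2 and Lemma 4.3. ∎

We have $\kappa(W_k)=k$ and $s(0)=0$. Propositions 3.4 and 4.4 therefore give

$$c|k|^{3/4}\le s(k)\le C|k|^{3/4}.\tag{4.2}$$

## §5. Attraction of bubbles

Let $A$ be an invariant connection on $V$ and let $p\in M$. We glue in a connection $B$ over $S^4$ at $p$, in one of two ways.

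*On the mirror:* $p\in Y$, and $B$ is an invariant connection on $W_k$. We use standard trivializations, and put $E_B=\mathcal{YM}(B)$ and $K=\mathrm{SO}(3)\times\mathrm O(2)$.

*In the interior:* $p\notin Y$, and $B$ is an instanton of charge $k$. We glue in the mirror image of $B$ at $\sigma(p)$, and put $E_B=|k|$ and $K=\mathrm{SO}(4)\times\mathrm{SO}(3)$.

In both cases the result is an invariant connection on $V_k$. The first factor of $K$ acts by rotating $\mathbb R^4$, fixing the $x_0$-axis in the mirror case. The second factor acts by rotating the frame of $B$ at $\infty$.

As in [24], we first change the metric conformally so that its Ricci tensor vanishes at $p$. This can be done invariantly. If $p\in Y$, the logarithm of the conformal factor is a cutoff of a quadratic polynomial determined by the Ricci tensor at $p$, which is $\sigma$-invariant. In normal coordinates the metric is now $\delta+h+O(r^3)$, where $r=|x|$. Here $h$ is quadratic in $x$ and linear in the Weyl tensor at $p$.

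In radial gauges at $p$ and at $\infty$, the connection forms of $A$ and $B$ are
$$a=a_0+O(r^2),\qquad a_0=\tfrac12\iota_xF,$$
$$b=b_0+O(r^{-4}),\qquad b_0=\tfrac12r^{-4}\iota_xG,$$
with the corresponding estimates for derivatives. Here $F=F_A(p)$, and $G$ is the curvature of $B$ at $\infty$ in the coordinate $x/r^2$.

Let $b^\lambda$ be the pullback of $b$ under $x\mapsto x/\lambda$. Let $\chi_1$ be a radial cutoff function that rises from $0$ to $1$ on $\lambda^{3/4}\le r\le2\lambda^{3/4}$. Let $\chi_2$ fall from $1$ to $0$ on $\lambda^{1/4}\le r\le2\lambda^{1/4}$. Define $A_\lambda$ to be $\chi_1a+\chi_2b^\lambda$ on the neck $\lambda^{3/4}\le r\le2\lambda^{1/4}$. Inside the neck let it be the rescaled $B$, and outside let it be $A$.

**Lemma 5.1.** *As $\lambda\to0$,*
$$\mathcal{YM}(A_\lambda)=\mathcal{YM}(A)+E_B+c\lambda^2\big(L-2\pi^2\langle F,G\rangle\big)+O(\lambda^{9/4}),$$
*where $c>0$. The number $L$ does not depend on the frame of $B$ at $\infty$, and has mean zero when $B$ is rotated by the first factor of $K$.*

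*Proof.* We compute the effect of the gluing on $\int|F_{A}|^2$ over a full ball around $p$. Its effect on $\mathcal{YM}$ is a fixed positive multiple of this.

Write $F_{A_\lambda}=F_1+F_2+Q$. Here $F_1$ and $F_2$ are the curvatures of $A$ cut off by $\chi_1$ and of the rescaled $B$ cut off by $\chi_2$. The term $Q$ is bilinear in $\chi_1a$ and $\chi_2b^\lambda$. On the neck,
$$|F_1|\le C,\qquad|F_2|\le C\lambda^2r^{-4},\qquad|Q|\le C\lambda^2r^{-2}.$$
The terms containing $Q$ therefore contribute $O(\lambda^{5/2})$.

Next, $\int|F_1|^2=\int|F_A|^2+O(\lambda^3)$. Since $|F_B|^2=O(r^{-8})$, expanding the metric gives
$$\int|F_2|^2=\int_{\mathbb R^4}|F_B|^2+\lambda^2L+O(\lambda^3),$$
where $L$ is the derivative of $\int_{\mathbb R^4}|F_B|^2$ with respect to the metric in the direction $h$. Thus $L$ is gauge invariant and linear in the Weyl tensor. Rotating $B$ has the same effect as rotating the Weyl tensor the opposite way. Under the subgroup $\mathrm{SO}(3)$ fixing the $x_0$-axis, Weyl tensors form two copies of the five-dimensional irreducible representation. Hence $L$ has mean zero.

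It remains to compute $2\int\langle F_1,F_2\rangle$. On the neck,
$$F_1=d(\chi_1a_0)+O(r),\qquad F_2=\lambda^2d(\chi_2b_0)+O(\lambda^3r^{-5}).$$
So this term is $2\lambda^2I+O(\lambda^{9/4})$, where $I=\int\langle d(\chi_1a_0),d(\chi_2b_0)\rangle$ is computed in the Euclidean metric.

Away from the origin $d^*da_0=0$, and by inversion $d^*db_0=0$. Also $\iota_{\partial_r}da_0=2a_0/r$ and $\iota_{\partial_r}db_0=-2b_0/r$. Split the integral at $r=\rho=\lambda^{1/2}$ and integrate by parts on each side. This gives
$$I=\int_{r=\rho}\big(\langle a_0,\iota_{\partial_r}db_0\rangle-\langle\iota_{\partial_r}da_0,b_0\rangle\big)=-\frac4\rho\int_{r=\rho}\langle a_0,b_0\rangle=-\pi^2\langle F,G\rangle.\qquad∎$$

Letting $\lambda\to0$ we obtain

$$m(V_k)\le m(V)+s(k),\qquad s(j+k)\le s(j)+s(k),\qquad s(k)\le|k|.\tag{5.1}$$

To make such inequalities strict we need $\langle F,G\rangle\neq0$. At a point of the mirror, the curvature of an invariant connection has two parts. The tangential part $(F_{ij})_{i,j\ge1}$ takes values in $\mathbb Re_3$, and the normal part $(F_{0i})$ takes values in $e_3^\perp$.

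**Lemma 5.2.** *Let $A$ be a non-flat invariant Yang–Mills connection.*

**(a)** *Neither $F_A^+$ nor $F_A^-$ vanishes identically on $M$.*

**(b)** *$F_A$ is nonzero at some point of $Y$.*

**(c)** *If $X$ is the round $S^4$, then neither the tangential nor the normal part of $F_A$ vanishes identically on $Y$.*

*Proof.* The forms $F_A$ and $F_A^\pm$ solve $d_A\phi=0=d_A^*\phi$. By Aronszajn's theorem [1], a solution that vanishes on an open set vanishes on $X$. Since $\sigma$ interchanges $F_A^+$ and $F_A^-$, this gives (a).

Suppose that $F_A$ vanishes at every point of $Y$. Then the form equal to $F_A$ on $M$ and to $0$ on $\sigma(M)$ is a weak solution of the same system. It is smooth by elliptic regularity, and hence zero. This gives (b).

For (c), work on $\mathbb R^4$. The tensor $T_{ij}=\langle\iota_iF_A,\iota_jF_A\rangle-\frac12|F_A|^2\delta_{ij}$ is divergence free and is $O(r^{-8})$. Integrating $\sum_j\partial_jT_{0j}=0$ over a half space gives $\int_{x_0=0}T_{00}=0$. This says that the normal and tangential parts have equal $L^2$-norms on the mirror. Now use (b). ∎

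**Proposition 5.3.** *Let $A$ be a non-flat invariant Yang–Mills connection on $V$. Let $k\ne0$, and suppose that $s(k)$ is attained or equals $|k|$. Then*
$$m(V_k)<\mathcal{YM}(A)+s(k).$$

*Proof.* We first choose $p$ and $B$ so that $E_B=s(k)$ and the function $\gamma\mapsto\langle F,\gamma G\rangle$ on $K$ is not identically zero.

Suppose that $s(k)$ is attained by $B$. By (4.2), $B$ is not flat. By Lemma 5.2(b) we can choose $p\in Y$ where the tangential or the normal part of $F_A$ is nonzero. By Lemma 5.2(c) we can rotate $S^4$, preserving its halves, so that the same part of $G$ is nonzero. The tangential and normal parts are irreducible representations of $K$, of dimensions three and six. Hence the span of $K\cdot G$ contains the whole of the relevant one, and is not orthogonal to $F$.

Suppose instead that $s(k)=|k|$. Let $B$ be an instanton of charge $k$ with $G\ne0$. Then $G$ lies in one of the irreducible representations $\Lambda^\pm\otimes\mathbb R^3$ of $K$. By Lemma 5.2(a) we can choose an interior point $p$ where the same component of $F_A$ is nonzero.

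In either case $\langle F,\gamma G\rangle$ has mean zero over the second factor of $K$, since that factor fixes no nonzero vector in $\mathbb R^3$. The number $L$ is unaffected by the second factor and has mean zero over the first. Thus the coefficient of $\lambda^2$ in Lemma 5.1 is a nonconstant function on $K$ with mean zero. Choose $\gamma$ where it is negative, and take $\lambda$ small. ∎

## §6. Minimizing sequences

We regularize minimizing sequences by the Yang–Mills flow $\partial_tA=-d_A^*F_A$. We use two theorems of Waldron, valid on any closed four-manifold.

(i) A smooth solution on $[0,T)$, with $T<\infty$, converges smoothly as $t\to T$ ([21] Theorem 1.1).

(ii) Let $A_n(t)$ be smooth solutions on $[0,1)$ with bounded energy and with $\int_0^1\|d^*_{A_n}F_{A_n}\|_{L^2}^2dt\to0$. Then, for a subsequence, there are a finite set $S$, a Yang–Mills connection $A_\infty$ on a bundle $V_\infty$ over $X\setminus S$, and bundle isomorphisms $u_n$ over an exhaustion of $X\setminus S$, such that $u_n^*A_n(\frac12)\to A_\infty$ in $C^\infty_{\rm loc}$. A definite amount of energy concentrates at each point of $S$ ([22] Theorems 1.1 and 1.3).

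By Uhlenbeck's theorem on removable singularities [18], $V_\infty$ and $A_\infty$ extend smoothly over $S$.

**Proposition 6.1.** *Let $A_n$ be a minimizing sequence of invariant connections on $V$. After passing to a subsequence, there are an invariant Yang–Mills connection $A_\infty$ on an equivariant bundle $V_\infty$, points $p_1,\dots,p_l\in M$ with $l\geq0$, numbers $\theta_i>0$ and integers $k_i$ such that:*

*(1) $|F_{A_n}|^2dx\to|F_{A_\infty}|^2dx+16\pi^2\sum\theta_i\delta_{p_i}$ as measures on $M$;*

*(2) $V\cong(V_\infty)_k$, where $k=\sum k_i$;*

*(3) $\theta_i\ge s(k_i)$ for all $i$, and $\theta_i\ge|k_i|$ if $p_i\notin Y$.*

*Proof.* The short time solution of the flow given by the DeTurck construction ([4] §6.3), with the initial connection as reference, is invariant. By (i) it continues as an invariant solution for all time. Start the flow at $A_n$. The energy stays at least $m(V)$, so $\int_0^1\|d^*F\|_{L^2}^2dt\to0$ and (ii) applies.

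For a fixed smooth function $\varphi$,
$$\Big|\frac d{dt}\int\varphi|F|^2\Big|\le C\big(\|d^*F\|_{L^2}^2+\|F\|_{L^2}\|d^*F\|_{L^2}\big).$$
Hence the limit of the energy measures does not depend on $t$, and $S$ is the set of its atoms. In particular $S$ is $\sigma$-invariant. We replace $A_n$ by $A_n(\frac12)$, and (1) follows.

The isomorphisms $u_n:V_\infty\to V$ need not be equivariant. As in [12], we deal with this by following the lifts $\tau_n=u_n^{-1}\tau u_n$. These are isometries that preserve the convergent connections $u_n^*A_n$, so all their derivatives are locally bounded. A subsequence converges smoothly on $X\setminus S$ to an involution $\tau_\infty$ that preserves $A_\infty$. Being parallel, $\tau_\infty$ extends over $S$. This makes $V_\infty$ an equivariant bundle.

The endomorphisms $w_n=\frac12(1+\tau_n\tau_\infty)$ converge to $1$ and satisfy $\tau_nw_n=w_n\tau_\infty$. So do their orthogonal parts $w_n(w_n^*w_n)^{-1/2}$. After composing with these, we may assume that the $u_n$ are equivariant.

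Fix a small $r$. The radial gauge of $A_\infty$ at $p_i$, transported by $u_n$, trivializes $V$ over the annulus $B_{2r}(p_i)\setminus B_r(p_i)$. This trivialization is standard if $p_i\in Y$. In it, $A_n$ converges smoothly to a form $a$ with $|a|\le Cr$ and $|\nabla a|\le C$.

Cut off $A_n$ radially on the annulus, transfer it to $\mathbb R^4$ by normal coordinates, and extend it trivially over the rest of $S^4$. If $p_i\in Y$, we obtain an invariant connection on some $W_{k_i}$. If $p_i\notin Y$, we obtain a connection with some instanton number $k_i$. Statement (2) follows from Lemma 3.1.

Let $n\to\infty$ and then $r\to0$. The normalized energy of the new connection, over the hemisphere in the first case and over $S^4$ in the second, tends to $\theta_i$. It is at least $s(k_i)$ in the first case, and at least $|k_i|\ge s(k_i)$ in the second. By (4.2) the $k_i$ stay bounded, so they are constant along a diagonal subsequence. This gives (3). ∎

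*Proof of Theorem 3.* The bounds are (4.2). They show that only finitely many values of $s$ lie below any given number, so we may prove the alternative by induction on $s(k)$. The case $k=0$ is trivial.

Let $k\ne0$ and take a minimizing sequence on $W_k$. We normalize it by Hersch's method [7]. The conformal dilations of $S^4$ toward points of the equator commute with $\sigma$, and are parametrized by the open ball bounded by the equator. The center of mass of the transformed energy measure lies in the same ball. As a function of the parameter, it extends continuously by the identity on the boundary, so it has a zero. We may therefore assume that each energy measure on $S^4$ has center of mass zero.

Apply Proposition 6.1 and write $V_\infty\cong W_{k_0}$. Then $k=k_0+k_1+\dots+k_l$, and by (5.1)
$$s(k)=\mathcal{YM}(A_\infty)+\sum_{i=1}^l\theta_i\ge\sum_{i=0}^ls(k_i)\ge s(k).\tag{6.1}$$
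Hence $\mathcal{YM}(A_\infty)=s(k_0)$ and $\theta_i=s(k_i)$.

Suppose that exactly one of $k_0,\dots,k_l$ is nonzero. If it is $k_0$, then $A_\infty$ attains $s(k)$. If it is $k_i$ with $p_i\notin Y$, then $s(k)=\theta_i\ge|k|$, so $s(k)=|k|$. If it is $k_i$ with $p_i\in Y$, then all the energy concentrates at one point of $S^4$, contrary to the normalization.

Suppose that at least two are nonzero. Then $s(k_i)<s(k)$ for every $i$, so the induction hypothesis applies to each. If $s(k_i)=|k_i|$ for all $i$, then $s(k)\ge|k|$ and we are done. Otherwise some $s(k_i)$ with $k_i\ne0$ is attained, necessarily by a non-flat connection. Choose $j\ne i$ with $k_j\ne0$. Proposition 5.3, with $X=S^4$, gives
$$s(k_i+k_j)<s(k_i)+s(k_j).$$
By (5.1) this contradicts (6.1). ∎

*Proof of Theorem 2, (2)⇒(1).* Apply Proposition 6.1 to a minimizing sequence. By (5.1),
$$m(V)=\mathcal{YM}(A_\infty)+\sum\theta_i\ge\mathcal{YM}(A_\infty)+s(k).$$
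Suppose that $k\ne0$. If $A_\infty$ is flat, this contradicts Condition (2), since $V_\infty\cong V_{-k}$. If $A_\infty$ is not flat, it contradicts Proposition 5.3, which applies by Theorem 3.

Hence $k=0$ and $V_\infty\cong V$. Then $\mathcal{YM}(A_\infty)\ge m(V)$, so there are no atoms and $A_\infty$ is a minimizer.

If the $A_n$ are themselves minimizers, then the flow does not move them. Since $S$ is empty, the equivariant isomorphisms $u_n$ in the proof of Proposition 6.1 make a subsequence converge smoothly on $X$. This proves the compactness assertion. ∎

*Proof of Theorem 2, (1)⇒(2).* Suppose that $V_{-k}$ has a flat invariant connection, that $k\ne0$, and that $m(V)\ge s(k)$. Glue a minimizing sequence on $W_k$ into the flat connection at a point of $Y$, with scales that tend to zero fast enough. By Lemma 5.1 the energies tend to $s(k)$. The result is a minimizing sequence on $V$ that concentrates. ∎

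*Proof of Theorem 1.* In each case we choose a family of equivariant bundles that are all isomorphic as $\mathrm{SO}(3)$-bundles.

In case (a), take the bundles $V^j$ of Proposition 3.4(b), with $j\ne0$. Every $(V^j)_k$ has nonzero flux, and so has no flat invariant connection. By Theorem 2, $m(V^j)$ is attained.

In case (b), choose $w\in H^2(M;\mathbb Z_2)$ that is nonzero on the given sphere. Since $M$ has the homotopy type of a complex of dimension at most three, there is an $\mathrm{SO}(3)$-bundle $U$ over $M$ with $w_2(U)=w$. The Euler class of $U|_Y$ is a torsion element of the free group $H^3(Y;\mathbb Z)$, so $U|_Y$ has a unit section $\xi$. Take the bundles $V_k$, where $V=V(\xi)$. Each pulls back to a nontrivial bundle over $S^2$, and so has no flat connection. By Theorem 2, $m(V_k)$ is attained. The flux is zero, since $b_1(Y)=0$.

In case (c), take the bundles $W_k$. By Theorem 3, $m(W_k)$ is attained for large $|k|$.

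For large indices, $N$ is comparable to $|j|^2$ in case (a), and to $|k|$ in cases (b) and (c). By Propositions 3.4 and 4.4, the energy of the minimizer lies between $cN^{3/4}$ and $CN^{3/4}$. In particular it tends to infinity. By the second part of Proposition 4.4, the minimizer has holonomy $\mathrm{SO}(3)$ once $N$ is large. Being invariant and non-flat, it is neither selfdual nor anti-selfdual.

A connection with holonomy $\mathrm{SO}(3)$ is invariant under at most one lift of $\sigma$, because two such lifts differ by a parallel gauge transformation. So gauge equivalent minimizers live on isomorphic equivariant bundles. In cases (b) and (c) the bundles are distinguished by $\kappa$. In case (a) the flux distinguishes them up to a bounded number of sign changes. Counting the indices with $|k|\le cE^{4/3}$, or with $|j|\le cE^{2/3}$, gives the stated bounds.

Finally, let $X$ be simply connected with $b_2(X)>0$. Folding along the mirror retracts $X$ onto $M$. Hence $M$ is simply connected, and
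$$H_2(X;\mathbb Z_2)\cong H_2(M;\mathbb Z_2)\oplus H_2(M,Y;\mathbb Z_2).$$
The two summands have the same dimension by duality, so the first is nonzero. By the Hurewicz theorem it is generated by spheres. Thus (a) or (b) holds. ∎

## References

[1] N. Aronszajn, *A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order*, J. Math. Pures Appl. **36** (1957) 235–249.

[2] G. Bor, *Yang-Mills fields which are not self-dual*, Comm. Math. Phys. **145** (1992) 393–410.

[3] H. Brezis and J.-M. Coron, *Large solutions for harmonic maps in two dimensions*, Comm. Math. Phys. **92** (1983) 203–215.

[4] S.K. Donaldson and P.B. Kronheimer, *The geometry of four-manifolds*, Oxford Univ. Press, 1990.

[5] U. Gritsch, *Morse theory for the Yang-Mills functional via equivariant homotopy theory*, Trans. Amer. Math. Soc. **352** (2000) 3473–3493.

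[6] M. Gromov, *Homotopical effects of dilatation*, J. Differential Geom. **13** (1978) 303–310.

[7] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris Sér. A **270** (1970) 1645–1648.

[8] T. Isobe and A. Marini, *On topologically distinct solutions of the Dirichlet problem for Yang-Mills connections*, Calc. Var. Partial Differential Equations **5** (1997) 345–358.

[9] F. Lin and Y. Yang, *Existence of energy minimizers as stable knotted solitons in the Faddeev model*, Comm. Math. Phys. **249** (2004) 273–303.

[10] T.H. Parker, *A Morse theory for equivariant Yang-Mills*, Duke Math. J. **66** (1992) 337–356.

[11] J. Peetre, *Espaces d'interpolation et théorème de Soboleff*, Ann. Inst. Fourier **16** (1966) 279–317.

[12] J. Råde, *A compactness theorem for invariant connections*, arXiv:dg-ga/9704007.

[13] T. Rivière, *Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$*, Comm. Anal. Geom. **6** (1998) 427–483.

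[14] L. Sadun and J. Segert, *Non-self-dual Yang-Mills connections with quadrupole symmetry*, Comm. Math. Phys. **145** (1992) 363–391.

[15] S. Sedlacek, *A direct method for minimizing the Yang-Mills functional over 4-manifolds*, Comm. Math. Phys. **86** (1982) 515–527.

[16] L.M. Sibner, R.J. Sibner and K. Uhlenbeck, *Solutions to Yang-Mills equations that are not self-dual*, Proc. Nat. Acad. Sci. U.S.A. **86** (1989) 8610–8613.

[17] C.H. Taubes, *Path-connected Yang-Mills moduli spaces*, J. Differential Geom. **19** (1984) 337–392.

[18] K. Uhlenbeck, *Removable singularities in Yang-Mills fields*, Comm. Math. Phys. **83** (1982) 11–29.

[19] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. **83** (1982) 31–42.

[20] A.F. Vakulenko and L.V. Kapitanskii, *Stability of solitons in $S^2$ in the nonlinear $\sigma$-model*, Soviet Phys. Dokl. **24** (1979) 433–434.

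[21] A. Waldron, *Long-time existence for Yang-Mills flow*, Invent. Math. **217** (2019) 1069–1147.

[22] A. Waldron, *Uhlenbeck compactness for Yang-Mills flow in higher dimensions*, Calc. Var. Partial Differential Equations **62** (2023); arXiv:1812.10863.

[23] H.-Y. Wang, *The existence of nonminimal solutions to the Yang-Mills equation with group $\mathrm{SU}(2)$ on $S^2\times S^2$ and $S^1\times S^3$*, J. Differential Geom. **34** (1991) 701–767.

[24] H. Yin, *Direct minimizing method for Yang-Mills energy over $SO(3)$ bundle*, arXiv:2109.09311.
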